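\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bs}{\boldsymbol}
\newcommand{\bb}{\mathbb}
\newcommand{\cl}{\mathcal}
\newcommand{\im}{{\sf i}}
\newcommand{\e}{{\sf e}}

\title{Sparse rational interpolation in polynomial time\\ from direction-only measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a fraction $f/g$ of two coprime integer polynomials from its approximate values at roots of unity. The known algorithms for this task are exponential either in the number of terms or in the bit length of the degree. We give a randomized algorithm that returns $f$ and $g$ exactly, in time polynomial in the number of variables, the number of terms, and the bit lengths of the degree and of the coefficients. No genericity is assumed. A value of $f/g$ reveals only the direction of the vector $(f,g)$. As in phase-only compressive sensing, we turn these directions into a linear system whose matrix is built from the data. This matrix is exponentially large and can be very badly conditioned. We prove that the dimension of its kernel can nevertheless be estimated from polynomially many samples taken in short random windows. These estimates locate the exponents one bit at a time, and a normalized least squares problem then gives the coefficients.
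\end{abstract}

\section{Introduction}
\label{sec:intro}

In 1988, Ben-Or and Tiwari~\cite{BT} showed that a polynomial hidden in a black box can be reconstructed from a number of values that depends only on its number of terms. Later work obtained running times of the same quality. In particular, Mansour~\cite{Man} gave a randomized algorithm that reads approximate values at complex roots of unity, and whose cost is polynomial in the number $n$ of variables, the number $t$ of terms, the logarithm of the degree $D$, and the size of the coefficients. This is polynomial time in the usual sense, since these parameters measure the length of the answer.

Grigoriev, Karpinski and Singer took up the same question for a quotient of two sparse polynomials in 1990~\cite{GKS90}. Their algorithm~\cite{GKS94} depends polynomially on $\log D$, but exponentially on $t$. Kaltofen and Nehring~\cite{KN} later proposed a modular method. It is conjectured to be polynomial in $\log D$, and it is also exponential in $t$. A second line of work treats fractions in lowest terms by restricting them to curves and using dense univariate interpolation~\cite{KT,KY,CL,HL}. These methods are polynomial in $t$ and $D$, hence exponential in $\log D$. To our knowledge, it has remained open whether one algorithm can be polynomial in both $t$ and $\log D$, even for univariate fractions in lowest terms.

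This paper makes two contributions. First, we answer this question positively for fractions in lowest terms, in any number of variables and in the numerical evaluation model of~\cite{Man} (Thm~\ref{thm:main}). The guarantee holds for every such fraction with integer coefficients; only the algorithm is random.

Second, we provide the tool behind this result. Given a union $\Omega$ of a few intervals, which may be exponentially long, consider the space of all representations of the fraction whose exponents lie in $\Omega$. We show that its dimension can be estimated in polynomial time, up to any inverse polynomial fraction of $|\Omega|$ (Thm~\ref{thm:nullity}).

Our result does not subsume~\cite{GKS94,KN}. These works use exact rational or modular evaluations, and they also find sparse representations that are not in lowest terms. We do not treat those variants.

Our method starts from the work of Jacques and Feuillen on phase-only compressive sensing~\cite{JF}. When each measurement is known only up to its amplitude, they express consistency with the observed directions as homogeneous linear equations and add one normalization. Recovery then follows from a bound on the singular values of the resulting data-dependent matrix. The value of a fraction is a measurement of this kind, and the consistency equations are those of classical Cauchy interpolation. In~\cite{JF}, the bound is a restricted isometry property (RIP). No RIP holds here (Rem.~\ref{rem:norip}), and we replace it by the fact that \emph{few} nonzero singular values are very small.

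Several other ingredients are borrowed. The count of small singular values is L\"uck's determinant argument~\cite{Luck}, which Elek~\cite{Elek} used to estimate Betti numbers by sampling. We also use Landau's trace argument~\cite{Landau}, a sampling lemma in the manner of Cohen et al.~\cite{Cohen}, and the multipole expansion of the Cauchy kernel~\cite{GR}; see~\cite{Karnik} for a related comparison of band-limited and windowed Fourier spaces. Coarse-to-fine searches for frequencies appear in~\cite{Man,AGS}. Those searches are guided by energy, which we cannot observe, while ours is guided by dimension.

Sec.~\ref{sec:prelim} collects the standard facts that we need. Sec.~\ref{sec:model} defines the problem, linearizes it, and explains how to find the exponents. Sec.~\ref{sec:exact} recovers the coefficients and states the main theorem. The longer proofs are gathered in Sec.~\ref{sec:proofs}, and Sec.~\ref{sec:conclusion} lists open questions.

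\paragraph*{Notations and conventions:} Logarithms are in base $2$, $\bb N=\{0,1,\dots\}$, and $C$ denotes an absolute constant. We set $\bb T=\bb R/\bb Z$ and $\e(\theta)=\exp(2\pi\im\theta)$, applied entrywise to vectors. Intervals of exponents contain only integers. A \emph{$w$-block} is an interval $[j,j+w)$ with $j\in w\bb N$. We write $|\cdot|$ for cardinality or Lebesgue measure, and $\|\cdot\|$ for the Euclidean, $L^2$ or operator norm. A Laurent polynomial is identified with its coefficient vector and with its restriction to the torus; by Parseval's identity, the two norms agree. Its support is its set of exponents, and $\|\cdot\|_1$ is the $\ell_1$-norm of its coefficients.

\section{Preliminaries}
\label{sec:prelim}

For a linear map $\bs A$ on a finite-dimensional Hilbert space and $\sigma\geq0$, let $\cl N(\bs A,\sigma)$ be the number of eigenvalues of $\bs A^*\bs A$ in $[0,\sigma^2]$. By the min-max principle, this is the largest dimension of a subspace on which $\|\bs A\bs c\|\leq\sigma\|\bs c\|$. It is additive over orthogonal direct sums, and
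\begin{equation}
\label{eq:weyl}
\cl N(\bs A,\sigma)\leq\cl N(\bs A',\sigma+\|\bs A-\bs A'\|).
\end{equation}
If $\bs A$ has entries in $\bb Q[\im]$ and $\sigma\in\bb Q$, then $\cl N(\bs A,\sigma)$ can be computed exactly in polynomial time. Indeed, the characteristic polynomial of $\bs A^*\bs A-\sigma^2\bs I$ has only real roots, so Descartes' rule counts the positive ones.

We use the following classical consequence of Jensen's formula.

\begin{theorem}[Mahler~\cite{Mahler}]
\label{thm:mahler}
If $\phi$ is a nonzero Laurent polynomial in $n$ variables with integer coefficients, then $\int_{\bb T^n}\log|\phi(\e(\bs\omega))|\,{\rm d}\bs\omega\geq0$.
\end{theorem}

In particular, $\phi\neq0$ almost everywhere on the torus. If moreover $\|\phi\|_1\leq B$, then $\log(B/|\phi|)$ is nonnegative and has mean at most $\log B$. For $\bs\omega$ uniform in $\bb T^n$ and $\tau>0$, Markov's inequality gives
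\begin{equation}
\label{eq:small}
\bb P\big[\,|\phi(\e(\bs\omega))|<2^{-\tau}\big]\leq(\log B)/\tau.
\end{equation}

Finally, we recall Kronecker's substitution. Given an integer $D\geq2$, put $\bs\kappa=(1,2D,\dots,(2D)^{n-1})$. Write $\bs\alpha\prec\bs\beta$ if the last nonzero entry of $\bs\beta-\bs\alpha$ is positive. This is a translation invariant total order on $\bb Z^n$. On $(-D,D)^n$, the map $\bs\alpha\mapsto\bs\kappa\cdot\bs\alpha$ is injective, it is inverted by expansion in base $2D$ with signed digits, and it is positive exactly when $\bs\alpha\succ\bs 0$.

\section{Direction-only Sensing of a Fraction}
\label{sec:model}

Let $f,g\in\bb Z[x_1,\dots,x_n]$ be nonzero polynomials with no common factor. We are given integers $t\geq1$ and $D,B\geq2$ such that
\begin{equation}
\label{eq:class}
|{\rm supp}\,f\cup{\rm supp}\,g|\leq t,\qquad \deg_{x_i}f,\ \deg_{x_i}g<D\ \text{ for all } i,\qquad \|f\|_1+\|g\|_1\leq B.
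\end{equation}
Knowing $R=f/g$ at the point $\e(\bs\omega)$ amounts to knowing the complex line spanned by $(R,1)$. Equivalently, we know the unit vector
\begin{equation}
\label{eq:model}
\bs z(\bs\omega)=\frac{\big(f(\e(\bs\omega)),\,g(\e(\bs\omega))\big)}{\big\|\big(f(\e(\bs\omega)),\,g(\e(\bs\omega))\big)\big\|}\in\bb C^2
\end{equation}
up to a factor of modulus one.

Our \emph{black box} receives a point $\bs\omega\in\bb T^n$ with dyadic coordinates and a precision $b$. It returns an $O(b)$-bit vector within $2^{-b}$ of some unimodular multiple of $\bs z(\bs\omega)$. Its answer is arbitrary if $g(\e(\bs\omega))=0$. An approximation of $R$ with small absolute or relative error provides such a vector. The unimodular factors only multiply the rows of the matrices $\bs A$ below. They leave $\|\bs A\bs c\|$ unchanged, so we ignore them.

Following~\cite{JF}, we call a pair $(u,v)$ of Laurent polynomials \emph{consistent} at $\bs\omega$ if
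\begin{equation}
\label{eq:consistent}
z_2(\bs\omega)\,u(\e(\bs\omega))-z_1(\bs\omega)\,v(\e(\bs\omega))=0.
\end{equation}
This equation is linear in $(u,v)$, its coefficients are observed, and $(f,g)$ satisfies it. The difficulty is that there are $2D^n$ unknowns.

We first arrange the exponents on a line. Divide $f$ and $g$ by the $\prec$-smallest monomial that occurs in either of them, which does not change $R$. From now on, $f$ and $g$ are thus coprime Laurent polynomials whose joint support $\Sigma\subset(-D,D)^n$ has minimum $\bs0$. Put
$$
S=\{\bs\kappa\cdot\bs\alpha:\bs\alpha\in\Sigma\}\subset[0,(2D)^n),\qquad d=\max S,
$$
and note that $0\in S$. To preserve coprimality, we introduce indeterminates $\bs y$ and the field $\bb F=\bb C(y_1,\dots,y_n)$. We define $F,G\in\bb F[X]$ by
$$
F(X)=f(y_1X^{\kappa_1},\dots,y_nX^{\kappa_n}),\qquad G(X)=g(y_1X^{\kappa_1},\dots,y_nX^{\kappa_n}).
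$$
Their joint support is $S$. For a finite set $\Omega\subset\bb N$, consider the $\bb F$-linear map
\begin{equation}
\label{eq:T}
\bs T_\Omega:(u,v)\mapsto uG-vF,\qquad u,v\in\bb F[X]\ \text{ supported in }\Omega.
\end{equation}
Let $\nu(\Omega)$ be the dimension of its kernel. We call it the \emph{nullity} of $\Omega$.

\begin{lemma}
\label{lem:kernel}
The kernel of $\bs T_\Omega$ consists of the pairs $(hF,hG)$, with $h\in\bb F[X]$, that are supported in $\Omega$. If $\Omega\subset[0,p)$, then every such $h\neq0$ has degree less than $p-d$.
\end{lemma}
\begin{proof}
The substitution $y_i\mapsto y_iX^{\kappa_i}$ is an automorphism of the factorial ring $\bb C[\bs y^{\pm1},X^{\pm1}]$. Hence $F$ and $G$ are coprime in this ring, and also in its localization $\bb F[X^{\pm1}]$. Thus $uG=vF$ forces $(u,v)=(hF,hG)$ for a Laurent polynomial $h$. One of $F,G$ has a nonzero constant term, so $h$ is a polynomial. One of them has degree $d$, which gives the degree bound.
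\end{proof}

A set containing $S+[0,w)$ carries $w$ shifts of $(F,G)$, so its nullity is at least $w$. This is why a rough knowledge of $\nu$ is informative.

\begin{theorem}[Exponents from approximate nullities]
\label{thm:search}
Let $2\leq L\leq w_0$ be powers of two with $w_0\geq(2D)^n$. Suppose that, for every power of two $w\in[L,w_0]$ and every union $\Omega$ of at most $30t$ $w$-blocks, we can request a number $\hat\nu(\Omega)$ with
\begin{equation}
\label{eq:accuracy}
|\hat\nu(\Omega)-\nu(\Omega)|\leq w/(5t).
\end{equation}
Then $O(t\log w_0)$ requests suffice to find a set of at most $15tL$ nonnegative integers that contains $S$.
\end{theorem}
\begin{proof}
We maintain a union $\Omega$ of at most $30t$ $w$-blocks such that $S+[0,4w)\subset\Omega$. Initially, $w=w_0$ and $\Omega=[0,5w_0)$. While $w\geq L$, we perform three steps.
\begin{enumerate}
\item Among the numbers $p$ such that $[p-w,p)$ is a block of $\Omega$, take the smallest with $\hat\nu(\Omega\cap[0,p))\geq5w/2$. Put $\Omega'=\Omega\cap[0,p)$.
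\item Mark each block $J$ of $\Omega'$ for which $\hat\nu(\Omega')-\hat\nu(\Omega'\setminus J)\geq w/(2t)$.
\item Replace $\Omega$ by the union of the sets $[j-w,j+2w)\cap\bb N$ over the marked blocks $[j,j+w)$. Then replace $w$ by $w/2$.
\end{enumerate}

Let $p'$ be the multiple of $w$ in $[d+3w,d+4w)$. It is one of the candidates in Step~1. The set $\Omega\cap[0,p')$ contains $S+[0,3w)$, so its nullity is at least $3w$. By \eqref{eq:accuracy}, $p$ exists and $p\leq p'$. Conversely, $\nu(\Omega')>2w$, so Lemma~\ref{lem:kernel} gives $p-d>2w$. Therefore $\ell:=p-d$ satisfies $2w<\ell<4w$, and $S+[0,\ell)\subset\Omega'$. The kernel of $\bs T_{\Omega'}$ is thus exactly $\{(hF,hG):\deg h<\ell\}$.

If a block $J$ does not meet $S+[0,\ell)$, removing it leaves this kernel unchanged. The difference in Step~2 is then at most $2w/(5t)$, and $J$ is not marked. Hence at most $5t$ blocks are marked.

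Now let $s\in S$, say $s\in{\rm supp}\,F$; the other case is symmetric. Let $J=[j,j+w)$ be the block with $s\leq j<s+w$. Then $J\subset s+[0,\ell)\subset\Omega'$. Consider the $w\times\ell$ matrix that maps $h$ to the coefficients of $hF$ in $J$. It has no zero row, and each column has at most $t$ nonzero entries. A set of columns that spans the range must have a nonzero entry in every row, so the rank is at least $w/t$. It follows that $\nu(\Omega')-\nu(\Omega'\setminus J)\geq w/t$. The difference in Step~2 is at least $3w/(5t)$, and $J$ is marked.

Since $s+[0,2w)\subset[j-w,j+2w)$, and each marked block yields at most six $(w/2)$-blocks, Step~3 restores the invariant. The loop ends with $w=L/2$ and $|\Omega|\leq15tL$.
\end{proof}

\begin{remark}
\label{rem:norip}
The kernel of \eqref{eq:T} is not separated from the rest of the spectrum. Take $n=1$, $y_1=1$, $F=X^d$, $G=1-2X$ and $\Omega=[0,d]$. Then $\bs T_\Omega$ maps onto the polynomials of degree at most $2d$, and $(uG-vF)(1/2)=-2^{-d}v(1/2)$. Hence $\bs T_\Omega$ has a nonzero singular value that is at most $2^{-d}$, which is doubly exponentially small in the size of the input. We therefore cannot rely on a uniform lower bound such as the RIP of~\cite{JF}.
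\end{remark}

It remains to obtain \eqref{eq:accuracy} from the black box. Let $M\geq2$, $P$ and $\Delta$ be positive integers. Put $L=PM^2$ and $w=L\Delta$, and let $\Omega$ be a union of $m$ $w$-blocks. We keep one exponent out of $\Delta$ by setting
$$
\Lambda=\{j\in\bb N:j\Delta\in\Omega\},\qquad N=2|\Lambda|=2mL,\qquad K=4tMN.
$$
Note that $\Delta N=2|\Omega|$. We divide $\bb T$ into the \emph{windows} $I_q=[q/\Delta,(q+1)/\Delta)$, $0\leq q<\Delta$.

Draw $\bs r\in\bb T^n$ and $q$ uniformly and independently, and then draw $K$ independent uniform points $\theta_1,\dots,\theta_K$ of $I_q$. We define the $K\times N$ matrix $\bs A$, acting on $\bs c=(u_j,v_j)_{j\in\Lambda}$, by
\begin{equation}
\label{eq:A}
(\bs A\bs c)_i=z_2(\bs r+\theta_i\bs\kappa)\sum_{j\in\Lambda}u_j\,\e(j\Delta\theta_i)\ -\ z_1(\bs r+\theta_i\bs\kappa)\sum_{j\in\Lambda}v_j\,\e(j\Delta\theta_i).
\end{equation}
This is a local version of \eqref{eq:consistent}. It requires $K$ queries, and its size does not depend on $\Delta$. Our central result, proved in Sec.~\ref{sec:proof-nullity}, is that it reveals the nullity of $\Omega$.

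\begin{theorem}[Nullity from one random window]
\label{thm:nullity}
If
\begin{equation}
\label{eq:P}
P\geq4M\log B+8\qquad\text{and}\qquad 2^P\geq2MKN|\Omega|,
\end{equation}
then, for $\sigma=2^{-P/2}$,
$$
\nu(\Omega)-\frac{8|\Omega|}{M}\ \leq\ \Delta\,\bb E\,\cl N(\bs A,\sigma)\ \leq\ \Delta\,\bb E\,\cl N(\bs A,3\sigma)\ \leq\ \nu(\Omega)+\frac{8|\Omega|}{M}.
$$
\end{theorem}

By \eqref{eq:P}, $P$ needs to grow only logarithmically with $|\Omega|$ and $B$. The margin between $\sigma$ and $3\sigma$ will absorb the rounding errors.

\section{Exact Interpolation at Finite Precision}
\label{sec:exact}

Once few candidate exponents remain, we can proceed as in~\cite{JF}, by imposing consistency together with one normalization.

Let $\Gamma$ be a finite set with $\Sigma\subset\Gamma\subset\{\bs\alpha\in\bb Z^n:\bs\alpha\succeq\bs0\}$. Draw $800t|\Gamma|^2$ independent uniform points of $\bb T^n$. Let $\bs A_\Gamma$ be the matrix that maps a pair $(u,v)$ supported in $\Gamma$ to the left-hand sides of \eqref{eq:consistent} at these points. We sort its columns by increasing exponent for $\prec$, with $u$ before $v$ in case of a tie.

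\begin{theorem}[Coefficients from candidate exponents]
\label{thm:coeff}
Let $\gamma=B^{-2|\Gamma|}/2$. With probability at least $0.99$, the following holds. Given any matrix $\tilde{\bs A}$ over $\bb Q[\im]$ with $\|\tilde{\bs A}-\bs A_\Gamma\|\leq\gamma/(16B^3)$, one can compute a nonzero rational multiple of $(f,g)$ exactly, in time polynomial in $\log B$ and the size of $\tilde{\bs A}$.
\end{theorem}

Together, Thms~\ref{thm:search}, \ref{thm:nullity} and~\ref{thm:coeff} solve the interpolation problem.

\begin{theorem}[Sparse rational interpolation in polynomial time]
\label{thm:main}
There is a randomized algorithm with the following property. Let $f,g\in\bb Z[x_1,\dots,x_n]$ be nonzero polynomials with no common factor that satisfy \eqref{eq:class}. Given $n,t,D,B$ and a black box for $f/g$, the algorithm returns $\pm(f,g)$ with probability at least $0.9$. Its number of bit operations, its number of queries, and the length and precision of each query are polynomial in $n$, $t$, $\log D$ and $\log B$.
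\end{theorem}

The answer is unique up to sign, so repetition and a majority vote make the failure probability exponentially small.

\begin{remark}
Deciding whether two sparse integer polynomials have a common factor is NP-hard~\cite{Plaisted}. This does not conflict with Thm~\ref{thm:main}. The algorithm is promised that the reduced form of the fraction is sparse, and it does not certify that its output is reduced.
\end{remark}

\section{Proofs}
\label{sec:proofs}

We begin with three lemmata. They concern the spectrum of $\bs T_\Omega$, the passage to windows, and the passage to samples.

\subsection{Auxiliary lemmata}

The matrix of $\bs T_\Omega$ has entries in $\bb Z[\bs y^{\pm1}]$. For $\bs r\in\bb T^n$, let $\bs T_{\bs r}$ be the complex matrix obtained by setting $\bs y=\e(\bs r)$. For $\varphi=(\varphi_1,\varphi_2)\in L^2(\bb T)^2$, define
$$
(\bs Z_{\bs r}\varphi)(\theta)=z_2(\bs r+\theta\bs\kappa)\,\varphi_1(\theta)-z_1(\bs r+\theta\bs\kappa)\,\varphi_2(\theta).
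$$
This makes sense for all but finitely many $\theta$, since $\theta\mapsto g(\e(\bs r+\theta\bs\kappa))$ is a nonzero trigonometric polynomial. We have $\|\bs Z_{\bs r}\|\leq1$.

Let $V\subset L^2(\bb T)^2$ be the space of pairs of trigonometric polynomials with frequencies in $\Omega$, and let $\bs\Pi$ be the orthogonal projector onto $V$. We identify $X$ with $\e(\theta)$. For $\varphi\in V$, the function $\bs T_{\bs r}\varphi$ is $\bs Z_{\bs r}\varphi$ multiplied by the denominator of \eqref{eq:model}. Therefore
\begin{equation}
\label{eq:TZ}
\ker\bs T_{\bs r}=V\cap\ker\bs Z_{\bs r},\qquad|\bs T_{\bs r}\varphi|\leq B\,|\bs Z_{\bs r}\varphi|\ \text{ a.e.},\qquad\|\bs T_{\bs r}\|\leq B.
\end{equation}

The first lemma replaces the RIP. Its proof follows~\cite{Luck}.

\begin{lemma}
\label{lem:luck}
For $\bs r$ uniform in $\bb T^n$ and $0<\lambda<1$,
$$
\bb E\,\cl N(\bs T_{\bs r},\lambda B)\leq\nu(\Omega)+\frac{2|\Omega|\log B}{\log(1/\lambda)}.
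$$
\end{lemma}
\begin{proof}
Let $\rho=2|\Omega|-\nu(\Omega)$ be the rank of $\bs T_\Omega$, and let $\phi\in\bb Z[\bs y^{\pm1}]$ be a nonzero minor of order $\rho$. Almost surely $\phi(\e(\bs r))\neq0$, and then $\bs T_{\bs r}$ has rank $\rho$. By the Cauchy--Binet formula, the product of its nonzero singular values is at least $|\phi(\e(\bs r))|$. All of them are at most $B$. If $k$ of them are at most $\lambda B$, then $|\phi(\e(\bs r))|\leq B^\rho\lambda^k$. Taking logarithms and expectations, Thm~\ref{thm:mahler} gives $\log(1/\lambda)\,\bb Ek\leq\rho\log B$. Finally, $\cl N(\bs T_{\bs r},\lambda B)=\nu(\Omega)+k$.
\end{proof}

Next, the functions $\psi_{q,j}(\theta)=\sqrt\Delta\,1_{I_q}(\theta)\,\e(j\Delta\theta)$ are orthonormal in $L^2(\bb T)$. Let $W_q\subset L^2(\bb T)^2$ be the space of pairs of linear combinations of the $\psi_{q,j}$ with $j\in\Lambda$, and let $W=\bigoplus_qW_q$. Then $\dim W_q=N$ and $\dim W=\dim V=2|\Omega|$. We show that $W$ is extremely close to $V$, except in a small proportion of directions.

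\begin{lemma}
\label{lem:window}
There is a subspace $W^\circ\subset W$ of codimension at most $6|\Omega|/M$ such that
$$
\|\varphi-\bs\Pi\varphi\|\leq\varepsilon\|\varphi\|\quad\text{for all }\varphi\in W^\circ,\qquad\text{where }\varepsilon=2^{-P}\sqrt{|\Omega|}.
$$
\end{lemma}
\begin{proof}
The two components can be treated separately, so let $\varphi=\sum_{q,j}c_{q,j}\psi_{q,j}$ be scalar. The set $\Lambda$ is a union of $m$ $L$-blocks. Cut each of them into $M$ \emph{runs} of $PM$ consecutive integers. For each $q$ and each block, we require that $c_{q,j}=0$ on the first and the last run, and that
\begin{equation}
\label{eq:moments}
\textstyle\sum_{j\in\cl R}c_{q,j}\,j^i=0,\qquad0\leq i<P,
\end{equation}
on every other run $\cl R$. These are at most $3PM\cdot m\Delta=3|\Omega|/M$ linear conditions per component.

Let $k\in\bb Z\setminus\Omega$ and $\xi=k/\Delta$. For $j\in\Lambda$, the $k$-th Fourier coefficient of $\psi_{q,j}$ is
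$$
\hat\psi_{q,j}(k)=\frac{\beta_{q,k}}{j-\xi},\qquad\beta_{q,k}=\frac{\e(-(q+1)\xi)-\e(-q\xi)}{2\pi\im\sqrt\Delta},
$$
and $\beta_{q,k}$ does not depend on $j$. Let $\cl R$ be a run that is neither first nor last, with midpoint $j_0$. If its block starts at $j_1$, then $\xi<j_1$ or $\xi\geq j_1+L$. Hence $|\xi-j_0|\geq PM\geq2|j-j_0|$ for $j\in\cl R$. We use the identity
$$
\frac1{j-\xi}=-\sum_{i<P}\frac{(j-j_0)^i}{(\xi-j_0)^{i+1}}+\Big(\frac{j-j_0}{\xi-j_0}\Big)^{P}\frac1{j-\xi}.
$$
The sum is a polynomial in $j$ of degree less than $P$, so \eqref{eq:moments} cancels it. Adding up over runs and windows, we get
$$
\textstyle|\hat\varphi(k)|\leq2^{-P}\sum_{q,j}|c_{q,j}|\,|\hat\psi_{q,j}(k)|.
$$
Take the $\ell_2$-norm over $k\notin\Omega$. Since $\|\psi_{q,j}\|=1$, it is at most $2^{-P}\sum_{q,j}|c_{q,j}|$. There are $|\Omega|$ coefficients, so this is at most $\varepsilon\|\varphi\|$.
\end{proof}

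The third lemma says that a few random rows dominate most of the other rows, however ill-conditioned their distribution is. It is a variant of an argument in~\cite{Cohen}.

\begin{lemma}
\label{lem:sample}
Let $\bs a_0,\dots,\bs a_K$ be independent, identically distributed row vectors in $\bb C^N$. With probability at least $1-2N/K$,
$$
\textstyle|\bs a_0\bs c|^2\leq\sum_{i=1}^K|\bs a_i\bs c|^2\qquad\text{for all }\bs c\in\bb C^N.
$$
\end{lemma}
\begin{proof}
Let $\bs H$ be the orthogonal projector of $\bb C^{K+1}$ onto $\{(\bs a_i\bs c)_{i=0}^K:\bs c\in\bb C^N\}$. Call $i$ bad if $|\bs a_i\bs c|^2>\sum_{j\neq i}|\bs a_j\bs c|^2$ for some $\bs c$. Every $\bs x$ in the range of $\bs H$ satisfies $|x_i|^2\leq H_{ii}\|\bs x\|^2$, so a bad index has $H_{ii}>1/2$. The trace of $\bs H$ is at most $N$, hence at most $2N$ indices are bad. By exchangeability, the index $0$ is bad with probability at most $2N/(K+1)$.
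\end{proof}

\subsection{Proof of Thm~\ref{thm:nullity}}
\label{sec:proof-nullity}

For the analysis, we draw $K$ points in \emph{every} window, independently, and we call $\bs A_q$ the matrix \eqref{eq:A} of the window $I_q$. Then $\Delta\,\bb E\,\cl N(\bs A,\cdot)=\sum_q\bb E\,\cl N(\bs A_q,\cdot)$.

Let $\bs a(\theta)$ be the row of \eqref{eq:A} associated with a point $\theta$. If $\varphi\in W$ has coefficient vector $\bs c_q\in\bb C^N$ in $W_q$, then
\begin{equation}
\label{eq:row}
\textstyle(\bs Z_{\bs r}\varphi)(\theta)=\sqrt\Delta\,\bs a(\theta)\bs c_q\ \text{ for }\theta\in I_q,\qquad\|\varphi\|^2=\sum_q\|\bs c_q\|^2.
\end{equation}
The conditions \eqref{eq:P} give
\begin{equation}
\label{eq:eps}
\varepsilon^2/\sigma^2=2^{-P}|\Omega|\leq1/(2MKN),\qquad\varepsilon\leq\sigma\leq1/16.
\end{equation}
In particular, $\|\bs\Pi\varphi\|\geq\|\varphi\|/2$ on $W^\circ$. Thus $\bs\Pi$ maps $W^\circ$ bijectively onto a subspace of $V$ of codimension at most $6|\Omega|/M$.

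\medskip
We first prove the lower bound. Fix $\bs r$. Specialization cannot increase the rank, so $\dim\ker\bs T_{\bs r}\geq\nu(\Omega)$. The vectors $\varphi\in W^\circ$ with $\bs\Pi\varphi\in\ker\bs T_{\bs r}$ therefore form a space of dimension at least $\nu(\Omega)-6|\Omega|/M$. By \eqref{eq:TZ} and Lemma~\ref{lem:window}, they satisfy
$$
\|\bs Z_{\bs r}\varphi\|=\|\bs Z_{\bs r}(\varphi-\bs\Pi\varphi)\|\leq\varepsilon\|\varphi\|.
$$
The operator $\bs Z_{\bs r}$ acts pointwise, so its restriction to $W$ is the orthogonal direct sum of its restrictions to the $W_q$. With $n_q=\cl N(\bs Z_{\bs r}|_{W_q},\varepsilon)$, we obtain
$$
\textstyle\sum_qn_q\geq\nu(\Omega)-6|\Omega|/M.
$$

Choose a subspace of $W_q$ of dimension $n_q$ on which $\|\bs Z_{\bs r}\varphi\|\leq\varepsilon\|\varphi\|$. It does not depend on the sample points. For $\varphi\in W_q$, \eqref{eq:row} gives $\bb E\|\bs A_q\bs c_q\|^2=K\|\bs Z_{\bs r}\varphi\|^2$. The squared Frobenius norm of $\bs A_q$ on the chosen subspace thus has mean at most $KN\varepsilon^2$. By Markov's inequality and \eqref{eq:eps}, it exceeds $\sigma^2$ with probability at most $1/(2M)$. Hence $\bb E\,\cl N(\bs A_q,\sigma)\geq n_q-N/(2M)$. Summing over $q$ and averaging over $\bs r$, we find
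$$
\Delta\,\bb E\,\cl N(\bs A,\sigma)\geq\nu(\Omega)-7|\Omega|/M.
$$

\medskip
We now prove the upper bound. Fix $\bs r$ and all the sample points, and define the exceptional set
$$
\textstyle\cl E=\bigcup_q\big\{\theta\in I_q:\ |\bs a(\theta)\bs c|>\|\bs A_q\bs c\|\ \text{ for some }\bs c\in\bb C^N\big\}.
$$
Lemma~\ref{lem:sample}, applied in each window conditionally on $\bs r$, shows that $\bb E|\cl E|\leq2N/K$.

For each $q$, choose a subspace of $W_q$ of dimension $\cl N(\bs A_q,3\sigma)$ on which $\|\bs A_q\bs c_q\|\leq3\sigma\|\bs c_q\|$, and let $U$ be the sum of these subspaces. For $\varphi\in U$ and $\theta\in I_q\setminus\cl E$, \eqref{eq:row} gives $|(\bs Z_{\bs r}\varphi)(\theta)|^2\leq9\sigma^2\Delta\|\bs c_q\|^2$. Integrating, we get $\|1_{\cl E^c}\bs Z_{\bs r}\varphi\|\leq3\sigma\|\varphi\|$. If $\varphi\in U\cap W^\circ$ and $\varphi'=\bs\Pi\varphi$, then \eqref{eq:TZ} and Lemma~\ref{lem:window} yield
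\begin{equation}
\label{eq:outside}
\|1_{\cl E^c}\bs T_{\bs r}\varphi'\|\leq B(3\sigma+\varepsilon)\|\varphi\|\leq8\sigma B\|\varphi'\|.
\end{equation}

We remove $\cl E$ by a trace argument. The range of $\bs T_{\bs r}$ lies in the space $Y$ of trigonometric polynomials with frequencies in $\Omega+S$, and $\dim Y\leq t|\Omega|$. The quadratic form $\chi\mapsto\|1_{\cl E}\chi\|^2$ on $Y$ has trace $|\cl E|\dim Y$, as one sees in the Fourier basis. At most $2t|\Omega||\cl E|$ of its eigenvalues exceed $1/2$. There is thus a subspace $Y^\circ\subset Y$ of codimension at most $2t|\Omega||\cl E|$ on which $\|\chi\|\leq\sqrt2\,\|1_{\cl E^c}\chi\|$.

By \eqref{eq:outside}, we have $\|\bs T_{\bs r}\varphi'\|\leq12\sigma B\|\varphi'\|$ for all $\varphi'\in\bs\Pi(U\cap W^\circ)$ with $\bs T_{\bs r}\varphi'\in Y^\circ$. Counting the dimension of this subspace gives
$$
\sum_q\cl N(\bs A_q,3\sigma)\leq\cl N(\bs T_{\bs r},12\sigma B)+\frac{6|\Omega|}M+2t|\Omega||\cl E|.
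$$
We take expectations. By \eqref{eq:P}, $\log(1/(12\sigma))\geq P/2-4\geq2M\log B$, so Lemma~\ref{lem:luck} bounds the mean of the first term by $\nu(\Omega)+|\Omega|/M$. The last term has mean at most $4tN|\Omega|/K=|\Omega|/M$. This proves the upper bound, and the middle inequality is immediate.\qed

\subsection{Proof of Thm~\ref{thm:coeff}}

Let $\bs T$ be the integer matrix of the map $(u,v)\mapsto ug-vf$ on pairs supported in $\Gamma$, with its columns sorted as those of $\bs A_\Gamma$. We have $\|\bs T\|\leq B$ and, almost surely, $\ker\bs T\subset\ker\bs A_\Gamma$.

Let $\cl E\subset\bb T^n$ be the set of points where the left-hand side of \eqref{eq:consistent} exceeds $\|\bs A_\Gamma\bs c\|$ in modulus for some $\bs c=(u,v)$. Lemma~\ref{lem:sample} gives $\bb E|\cl E|\leq1/(200t|\Gamma|)$. With probability at least $0.99$, we thus have $|\cl E|\leq1/(2t|\Gamma|)$, and we assume this event.

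The polynomial $\chi=\bs T\bs c$ has at most $t|\Gamma|$ terms, so $|\chi|^2\leq t|\Gamma|\,\|\chi\|^2$ on the torus. Hence $\|1_{\cl E}\chi\|^2\leq\|\chi\|^2/2$. Outside $\cl E$, we have $|\chi|\leq B\|\bs A_\Gamma\bs c\|$. Therefore
\begin{equation}
\label{eq:lower}
\|\bs T\bs c\|\leq\sqrt2\,B\,\|\bs A_\Gamma\bs c\|\qquad\text{for all }\bs c.
\end{equation}
A family of independent columns of $\bs T$ has Gram determinant at least $1$ and singular values at most $B$. Its least singular value is thus at least $B^{1-2|\Gamma|}$. By \eqref{eq:lower}, the same columns of $\bs A_\Gamma$ have least singular value at least $\gamma$. Dependent columns of $\bs T$ remain dependent in $\bs A_\Gamma$.

Let $j$ be the first index such that the first $j$ columns of $\bs T$ are dependent, and put $\eta=\gamma/(16B^3)<\gamma/2$. By the above, $j$ is also the first index such that the matrix $\tilde{\bs A}_j$ formed by the first $j$ columns of $\tilde{\bs A}$ has $\cl N(\tilde{\bs A}_j,\gamma/2)>0$. We can therefore compute $j$.

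By coprimality, every nonzero element of $\ker\bs T$ is $(hf,hg)$ for a Laurent polynomial $h$. Its smallest exponent is that of $h$, so all exponents of $h$ are $\succeq\bs0$. Its largest exponent is then $\succ\max\Sigma$, unless $h$ is constant. Since $(f,g)\in\ker\bs T$, the dependence among the first $j$ columns is a multiple of $(f,g)$. Call it $\bs c$, with the normalization $c_j=1$. Its entries are rationals with denominators at most $B$, and $\|\bs c\|\leq B$.

Let $\hat{\bs c}$ minimize $\|\tilde{\bs A}_j\hat{\bs c}\|$ subject to $\hat c_j=1$. This least squares problem is solved exactly in polynomial time. We have $\|\tilde{\bs A}_j(\hat{\bs c}-\bs c)\|\leq2\|\tilde{\bs A}_j\bs c\|\leq2\eta B$. The vector $\hat{\bs c}-\bs c$ involves only the first $j-1$ columns, whose least singular value is at least $\gamma/2$. Hence
$$
\|\hat{\bs c}-\bs c\|\leq4\eta B/\gamma=1/(4B^2).
$$
Distinct rationals with denominators at most $B$ differ by at least $B^{-2}$, so continued fractions recover $\bs c$ from the real part of $\hat{\bs c}$.\qed

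\subsection{Proof of Thm~\ref{thm:main}}

We start by fixing the parameters. Let $M$ be the least power of two with $M\geq1500t^2$, and let $P$ be the least power of two with $P\geq C(t^2\log B+n\log D)$. Put $L=PM^2$, and let $w_0$ be the least power of two with $w_0\geq\max\{L,(2D)^n\}$. Every request of Thm~\ref{thm:search} has $N\leq60tL$ and $|\Omega|\leq30tw_0$. Thus $2MKN|\Omega|$ is at most $(2D)^n$ times a fixed polynomial in $t$ and $P$, and \eqref{eq:P} holds if $C$ is large enough.

We run the procedure of Thm~\ref{thm:search}. To answer a request, we set $\Delta=w/L$ and draw $Q$ fresh independent copies of the matrix \eqref{eq:A}. For each copy, we form a matrix $\tilde{\bs A}$ over $\bb Q[\im]$ with $\|\tilde{\bs A}-\bs A\|\leq\sigma$, as explained below. We let $\hat\nu(\Omega)$ be the average of the numbers $\Delta\,\cl N(\tilde{\bs A},2\sigma)$. By \eqref{eq:weyl},
$$
0\leq\Delta\,\cl N(\bs A,\sigma)\leq\Delta\,\cl N(\tilde{\bs A},2\sigma)\leq\Delta\,\cl N(\bs A,3\sigma)\leq2|\Omega|.
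$$
Apply Hoeffding's inequality to the two counts that involve $\bs A$, conditionally on the earlier requests. With Thm~\ref{thm:nullity}, it shows that
$$
|\hat\nu(\Omega)-\nu(\Omega)|\leq\frac{10|\Omega|}M\leq\frac{300tw}M\leq\frac w{5t}
$$
except with probability $2\exp(-2Q/M^2)$. There are $O(t\log w_0)$ requests, so a polynomial value of $Q$ makes all of them accurate with probability at least $0.99$. We abort if Step~1 finds no $p$, or if more than $5t$ blocks are marked. This bounds the running time in all cases.

We obtain at most $15tL$ nonnegative integers, among which are those of $S$. Let $\Gamma$ be the set of $\bs\alpha\in(-D,D)^n$ such that $\bs\kappa\cdot\bs\alpha$ is one of them. Then $\Sigma\subset\Gamma\subset\{\bs\alpha\succeq\bs0\}$ and $|\Gamma|\leq15tL$. With probability at least $0.99$, Thm~\ref{thm:coeff} returns the original pair $(f,g)$ up to a rational factor and a Laurent monomial. We clear the denominators and the negative exponents, and remove the common integer and monomial factors. The result is $\pm(f,g)$.

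It remains to produce the approximate matrices. The total number of queries is bounded by a known polynomial $Q'$ that does not depend on the working precision. All the matrices have polynomial size, and $\log(1/\sigma)$ and $\log(16B^3/\gamma)$ are polynomial. It therefore suffices to approximate every entry within $2^{-b}$, for a polynomial $b$.

Each point $\bs\omega$ used above is uniform in $\bb T^n$, conditionally on the earlier matrices. For \eqref{eq:A}, this is due to the uniform shift $\bs r$. Let $\tau=100Q'\log B$. By \eqref{eq:small} and a union bound, with probability at least $0.99$ all these points satisfy $|g(\e(\bs\omega))|\geq2^{-\tau}$.

The algorithm draws only the leading bits of its uniform random variables. It thus queries a dyadic point $\tilde{\bs\omega}$ whose coordinates are within some $\delta$ of those of $\bs\omega$. Between these two points, the vector $(f,g)$ changes by at most $2\pi nDB\delta$. If this is less than $2^{-\tau}$, then $g(\e(\tilde{\bs\omega}))\neq0$ and
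$$
\|\bs z(\tilde{\bs\omega})-\bs z(\bs\omega)\|\leq4\pi nDB\,2^\tau\delta.
$$
The frequencies of the exponentials in the matrices, and the entries of $\bs\kappa$, have polynomial bit length. Hence polynomially many random bits and polynomial precision give every entry within $2^{-b}$. The total failure probability is at most $0.03$.\qed

\section{Conclusion and Perspectives}
\label{sec:conclusion}

We have shown that a fraction in lowest terms can be interpolated from numerical values in time polynomial in the length of its sparse representation. As in~\cite{JF}, the unobserved amplitudes are eliminated by linear consistency equations. The matrix of these equations has no RIP, but the integrality of the coefficients limits its number of tiny singular values. This is enough to estimate its nullity locally, and the nullities determine the exponents.

Three questions remain. First, the polynomial in our running time has a high degree. We have not optimized it or implemented the algorithm, and a practical version would need a much cheaper estimate of the nullity.

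Second, some fractions, such as $(x^d-1)/(x-1)$, are sparse only before reduction. Thm~\ref{thm:nullity} does not use coprimality, but the search of Thm~\ref{thm:search} does. We do not know how to find an unreduced sparse representation in polynomial time.

Third, our windows rely on the archimedean absolute value. The argument gives no algorithm over finite fields, or for the modular black boxes of~\cite{KN}, and it leaves the polynomial-time question open in those models.

\begin{thebibliography}{99}
\footnotesize

\bibitem{AGS} A. Akavia, S. Goldwasser and S. Safra, ``Proving hard-core predicates using list decoding,'' \emph{Proc. FOCS}, 2003.

\bibitem{BT} M. Ben-Or and P. Tiwari, ``A deterministic algorithm for sparse multivariate polynomial interpolation,'' \emph{Proc. STOC}, 1988.

\bibitem{Cohen} M. B. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng and A. Sidford, ``Uniform sampling for matrix approximation,'' \emph{Proc. ITCS}, 2015.

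\bibitem{CL} A. Cuyt and W.-s. Lee, ``Sparse interpolation of multivariate rational functions,'' \emph{Theoret. Comput. Sci.}, vol. 412, 2011.

\bibitem{Elek} G. Elek, ``Betti numbers are testable,'' in \emph{Fete of Combinatorics and Computer Science}, Springer, 2010.

\bibitem{GR} L. Greengard and V. Rokhlin, ``A fast algorithm for particle simulations,'' \emph{J. Comput. Phys.}, vol. 73, 1987.

\bibitem{GKS90} D. Grigoriev, M. Karpinski and M. F. Singer, ``Interpolation of sparse rational functions without knowing bounds on exponents,'' \emph{Proc. FOCS}, 1990.

\bibitem{GKS94} D. Grigoriev, M. Karpinski and M. F. Singer, ``Computational complexity of sparse rational interpolation,'' \emph{SIAM J. Comput.}, vol. 23, 1994.

\bibitem{HL} J. van der Hoeven and G. Lecerf, ``On sparse interpolation of rational functions and gcds,'' \emph{ACM Commun. Comput. Algebra}, vol. 55, 2021.

\bibitem{JF} L. Jacques and T. Feuillen, ``The importance of phase in complex compressive sensing,'' arXiv:2001.02529, 2020.

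\bibitem{KN} E. Kaltofen and M. Nehring, ``Supersparse black box rational function interpolation,'' \emph{Proc. ISSAC}, 2011.

\bibitem{KT} E. Kaltofen and B. Trager, ``Computing with polynomials given by black boxes for their evaluations,'' \emph{J. Symbolic Comput.}, vol. 9, 1990.

\bibitem{KY} E. Kaltofen and Z. Yang, ``On exact and approximate interpolation of sparse rational functions,'' \emph{Proc. ISSAC}, 2007.

\bibitem{Karnik} S. Karnik, Z. Zhu, M. B. Wakin, J. Romberg and M. A. Davenport, ``The fast Slepian transform,'' \emph{Appl. Comput. Harmon. Anal.}, vol. 46, 2019.

\bibitem{Landau} H. J. Landau, ``Necessary density conditions for sampling and interpolation of certain entire functions,'' \emph{Acta Math.}, vol. 117, 1967.

\bibitem{Luck} W. L\"uck, ``Approximating $L^2$-invariants by their finite-dimensional analogues,'' \emph{Geom. Funct. Anal.}, vol. 4, 1994.

\bibitem{Mahler} K. Mahler, ``On some inequalities for polynomials in several variables,'' \emph{J. London Math. Soc.}, vol. 37, 1962.

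\bibitem{Man} Y. Mansour, ``Randomized interpolation and approximation of sparse polynomials,'' \emph{SIAM J. Comput.}, vol. 24, 1995.

\bibitem{Plaisted} D. A. Plaisted, ``New NP-hard and NP-complete polynomial and integer divisibility problems,'' \emph{Theoret. Comput. Sci.}, vol. 31, 1984.

\end{thebibliography}

\end{document}
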